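# Spontaneous dynamo action in Leray–Hopf solutions of the unforced MHD equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every viscosity and resistivity, on $\mathbb R^3$ and on $\mathbb T^3$, we construct Leray–Hopf solutions of the unforced MHD equations whose magnetic field vanishes initially and is nonzero immediately afterwards. This happens for a dense set of initial velocities. For the same velocities and any smooth compactly supported initial field, there is a continuum of Leray–Hopf solutions with distinct magnetic fields. The proof uses no computer assistance.

## 1. Introduction

On $\mathbb D=\mathbb R^3$ or $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, consider
$$\partial_tu+\operatorname{div}(u\otimes u-b\otimes b)+\nabla p=\nu\Delta u,\qquad \partial_tb=\eta\Delta b+\operatorname{curl}(u\times b),\qquad \operatorname{div}u=\operatorname{div}b=0. \tag{1.1}$$
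A *Leray–Hopf solution* is a weak solution, weakly continuous in $L^2$, that satisfies
$$\|(u,b)(t)\|_2^2+2\int_0^t\big(\nu\|\nabla u\|_2^2+\eta\|\nabla b\|_2^2\big)\le\|(u_{\rm in},b_{\rm in})\|_2^2. \tag{1.2}$$
Such solutions exist globally for all divergence-free $L^2$ data [20].

**Previous results.** Miao and Ye [1] proved non-uniqueness for (1.1) in $C_tL^2_x$ with nontrivial magnetic field. They recorded that uniqueness of Leray–Hopf solutions is open, even in $C_tL^2_x\cap L^2_t\dot H^1_x$. Other non-uniqueness results outside the Leray–Hopf class are in [2, 3, 4]. Onsager's conjecture for the ideal system is proved in [5].

For Navier–Stokes, Jia and Šverák [6] proposed a route to Leray–Hopf non-uniqueness, which Albritton, Brué and Colombo [7] carried out with a force. Without force, Hou, Wang and Yang [8] and Cadiot, Ionescu, Jia and Palasek [10] gave computer-assisted proofs. Hou, Qin, Song and Zhang [9] gave an analytic one.

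These results give non-unique Leray–Hopf solutions of (1.1), but all with $b\equiv0$. They do not say whether the magnetic field is determined by the data. The sharpest form of this question is whether $b_{\rm in}=0$ forces $b\equiv0$. The induction equation is linear and homogeneous in $b$, and dynamo theorems such as [13, 14] amplify a nonzero seed field. We show that no seed is needed.

**Theorem 1.** *Let $\nu,\eta>0$ and $N\ge1$. There is a dense subset $\mathscr U$ of the divergence-free fields in $L^2(\mathbb D)$, whose elements are smooth away from the origin and $O(|x|^{-1})$ near it, with the following property.*

*For every $u_{\rm in}\in\mathscr U$ and every divergence-free $b_{\rm in}\in C_c^\infty(\mathbb D)$, there are $T>0$ and Leray–Hopf solutions $(u^\rho,b^\rho)$, $\rho\in[-1,1]$, with datum $(u_{\rm in},b_{\rm in})$, such that on $[0,T]$:*

1. *They lie in $C_tL^2_x\cap L^2_tH^1_x$, are smooth for $t>0$, satisfy (1.2) with equality, and obey $\|u^\rho(t)\|_\infty\le Ct^{-1/2}$.*
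2. *The magnetic fields $b^\rho$ are pairwise distinct.*
3. *If $b_{\rm in}=0$, then $b^0\equiv0$, while for $\rho\neq0$*
$$0<\|b^\rho(t)\|_{L^2\cap L^\infty}\le Ct^N\qquad(0<t\le T).$$

To my knowledge, this is the first example of a Leray–Hopf solution that generates a magnetic field from zero. The velocity bound is borderline: if $u\in L^2_tL^\infty_x$, the energy estimate for $b$ shows that $b_{\rm in}=0$ implies $b\equiv0$. We make no claim about smooth initial velocities.

The main step is a self-similar dynamo whose velocity solves the *unforced* Navier–Stokes equations.

**Theorem 2.** *Let $\nu,\eta>0$ and $N\ge1$. There are $\lambda>1$ and an axisymmetric mild solution $\bar u$ of the unforced Navier–Stokes equations on $\mathbb R^3\times(0,\infty)$ with*
$$\lambda\bar u(\lambda x,\lambda^2t)=\bar u(x,t),\qquad t^{1/2}\|\bar u(t)\|_\infty+t^{1/8}\|\bar u(t)\|_4\le C.$$
*Its datum $\bar u_0$ is smooth away from $0$, and $|\bar u_0|\le C|x|^{-1}$. The induction equation with velocity $\bar u$ has a nonzero complex divergence-free solution $\beta\in L^\infty_{\rm loc}((0,\infty);L^2\cap L^\infty)$ with*
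$$\lambda\beta(\lambda x,\lambda^2t)=\mu\beta(x,t),\qquad|\mu|>\lambda^{2N}.$$

**Idea of the proof.** A diffusing swirling jet, the Batchelor vortex [15], is an exact Navier–Stokes solution. Between times $\varepsilon$ and $1$ it amplifies magnetic fields by about $\varepsilon^{-a}$, and $a$ can be made arbitrarily large (§3). It amplifies axisymmetric *velocity* perturbations by at most $C\varepsilon^{-n}$, with $n$ an absolute constant (§5).

This gap lets us cut the vortex off and superpose rescaled copies, at a cost far below the magnetic gain. Two auxiliary flows ensure that the field leaving one copy seeds the next larger one (§4, §6). The chain has no smallest member, so it needs no initial field.

The amplification mechanism is Ponomarenko's [11], in the smooth regime analysed by Gilbert [12] and treated rigorously in [13]. The stability estimate is a viscous form of Rayleigh's criterion for jets [16]. Gaussian similarity variables follow [17], and superpositions of separated scales appear in [9, 21]. The final step (§7) follows the scheme of [6, 7, 8].

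## 2. Conventions

Rescaling time and amplitudes, we take $\nu=1$. Write $x=(x',z)$, $r=|x'|$, $y=r^2/4$ and $x^\perp=(-x_2,x_1,0)$. Fix an even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $G_t$ be the kernel of $e^{\eta t\Delta}$, in dimension two or three according to context. Dot and cross products are complex bilinear.

A field has *mode $m$* if $f(R_\vartheta x)=e^{im\vartheta}R_\vartheta f(x)$ for all rotations $R_\vartheta$ about the $z$-axis. Mode $0$ means axisymmetric. The constant field $\mathbf e=(1,i,0)/\sqrt2$ has mode $1$.

Let $T_u(t,t')$ and $S_u(t,t')$ be the propagators, on divergence-free fields, of
$$\partial_tw=\Delta w-\mathbb P\operatorname{div}(u\otimes w+w\otimes u),\qquad\partial_tb=\eta\Delta b+\operatorname{curl}(u\times b).$$
Here $\mathbb P$ is the Leray projection. Put
$$\mathcal BF=-\int_0^te^{(t-t')\Delta}\mathbb P\operatorname{div}F\,dt',\qquad\mathcal CF=\int_0^te^{\eta(t-t')\Delta}\operatorname{curl}F\,dt',$$
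and $\mathcal B_uw=\mathcal B(u\otimes w+w\otimes u)$, $\mathcal C_ub=\mathcal C(u\times b)$. The kernels of $\mathcal B$ and $\mathcal C$ are bounded by $C(|x|+\sqrt{t-t'})^{-4}$. Picard iteration gives the following standard fact.

**(S)** If $|u|\le K$, then on time intervals of length $cK^{-2}$ the propagators obey the heat bounds
$$\|T_u\|_{2\to2}\le C,\qquad\|T_u\|_{2\to\infty}\le C(t-t')^{-3/4},\qquad\|T_u\mathbb P\operatorname{div}\|_{p\to p}\le C(t-t')^{-1/2},$$
and likewise for $S_u$ and $S_u\operatorname{curl}$.

A *columnar flow* is a field $U=\Omega(r,t)x^\perp+W(r,t)e_3$ that solves the heat equation. Since $U\cdot\nabla U$ is a gradient, columnar flows form a linear space of Navier–Stokes solutions.

Let $b$ be a mode-one solution of the induction equation with velocity $U$, and let $\hat b(x',\zeta,t)=\int be^{-i\zeta z}dz$. The horizontal part $B$ of $e^{\eta\zeta^2t}\hat b$ satisfies $\partial_\vartheta B=iB+B^\perp$. It therefore solves the closed planar equation
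$$\partial_tB=\eta\Delta B+\mathcal MB,\qquad\mathcal MB=-i(\Omega+\zeta W)B+(B\cdot\nabla\Omega)x^\perp. \tag{2.1}$$
If $|\mathcal M|\le K$ and $B(t_0)=\delta_0\mathbf e$, the Duhamel series gives, for $t'=t-t_0\le C/K$,
$$|B-G_{t'}\mathbf e|\le CKt'G_{t'},\qquad|\nabla B|\le Ct'^{-1/2}G_{2t'}. \tag{2.2}$$

We always associate to $B$ its *profile* $f$, defined by $B=t^{-1}f(x'/\sqrt t,\tau)$ with $\tau=\log t$. It solves
$$\partial_\tau f=-\mathcal Hf+t\mathcal Mf,\qquad\mathcal H=-\eta\Delta-\tfrac12x'\cdot\nabla-1.$$
Let $H$ be the space of planar mode-one fields in $L^2(e^{r^2/4\eta}dx')$. On $H$ the operator $\mathcal H$ is self-adjoint and nonnegative, with compact resolvent. Its eigenfunctions are $Q(\nabla)G_1$, where $Q$ is a homogeneous vector polynomial, with eigenvalue $\frac12\deg Q$.

## 3. The Batchelor vortex amplifies at an arbitrarily large rate

The Batchelor vortex is the columnar flow
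$$\Omega=\frac\Gamma t\,\Omega_*\Big(\frac yt\Big),\qquad W=\frac Jt\,e^{-y/t},\qquad\Omega_*(y)=\int_0^1e^{-\theta y}d\theta. \tag{3.1}$$
Its datum is $\Gamma y^{-1}x^\perp+4\pi J\delta_0e_3$. For this flow the profile equation is autonomous, with generator
$$\mathcal L_pf=-\mathcal Hf-i(\Gamma\Omega_*+pe^{-y})f+\Gamma(f\cdot\nabla\Omega_*)x^\perp,\qquad p=\zeta J.$$
Define $a=\sup\{\operatorname{Re}\mu:\ \mu\in\operatorname{spec}\mathcal L_p,\ p\in\mathbb R\}$. Then $a\le C\Gamma$.

**Lemma 3.** *We have $a\to\infty$ as $\Gamma\to\infty$. For fixed large $\Gamma$, $\|e^{\tau\mathcal L_p}\|\le Ce^{(a+1)\tau}$ uniformly in $p\in\mathbb R$ and $\tau\ge0$.*

*Proof.* **Rescaling.** Take $p=-\Gamma p_0$ with $p_0=\int_0^1\theta e^{1-\theta}d\theta$, and set $\phi=\Omega_*-p_0e^{-y}$. The function
$$e^y\phi_y=p_0-\int_0^1\theta e^{(1-\theta)y}d\theta$$
is strictly decreasing and vanishes at $y=1$, that is, at $r=2$. Hence $\Phi:=\phi(1)-\phi\ge c\min(1,(r-2)^2)$. At $r=2$,
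$$-\partial_r\Omega_*=k_1:=\int_0^1\theta e^{-\theta}d\theta,\qquad\partial_r^2\Phi=k_2:=\int_0^1\theta(1-\theta)e^{-\theta}d\theta<k_1.$$

Let $h=\Gamma^{-1/4}$. After conjugation by $e^{r^2/8\eta}$, the operator $h^2(\mathcal L_p+i\Gamma\phi(1))$ becomes
$$\mathcal A_hg=h^2\Big(\eta\Delta-\frac{r^2}{16\eta}+\frac12\Big)g+h^{-2}\big(i\Phi g+(g\cdot\nabla\Omega_*)x^\perp\big)$$
on unweighted $L^2$. Write $g=e^{i\vartheta}(g_re_r+g_\vartheta e_\vartheta)$ and $\tilde g=(g_r,h^2g_\vartheta)$. On $\tilde g$ the operator acts as
$$h^2\Big(\eta\big(\partial_r^2+\tfrac1r\partial_r-\tfrac2{r^2}\big)-\frac{r^2}{16\eta}+\frac12\Big)+\frac{i\Phi}{h^2}+\begin{pmatrix}0&-2i\eta r^{-2}\\ r\partial_r\Omega_*+2i\eta h^4r^{-2}&0\end{pmatrix}. \tag{3.2}$$
In the variable $\xi=(r-2)/h$, the coefficients converge locally to those of
$$\mathcal A_0=\eta\partial_\xi^2+\tfrac i2k_2\xi^2+\begin{pmatrix}0&-i\eta/2\\-2k_1&0\end{pmatrix}.$$
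This complex harmonic oscillator has compact resolvent. It has a Gaussian eigenfunction with eigenvalue
$$\mu_0=\sqrt{i\eta k_1}-\sqrt{-i\eta k_2/2},\qquad\operatorname{Re}\mu_0=\sqrt{\eta/2}\,\big(\sqrt{k_1}-\sqrt{k_2/2}\big)>0.$$

**Compactness.** Suppose $(\mu-\mathcal A_h)g=F$, with $\mu$ bounded and $F$ supported in $r\ge1$. Choose $d<1/8$ so that $|r\partial_r\Omega_*|\le\Phi/4$ for $r\le8d$.

Test the equation with $\chi_1^2\bar g$, where $\chi_1$ is a cutoff supported in $r\le8d$, and subtract the imaginary part from the real part. For small $h$ this gives $\|\chi_1g\|\le Ch^2\|g\nabla\chi_1\|$. Two nested cutoffs give
$$\|g\|_{L^2(r<2d)}\le Ch^4\|g\|\le Ch^2\|\tilde g\|.$$
On $r\ge d$ the matrix in (3.2) is bounded. The same test for (3.2), with $\chi_2=1-\chi(r/d)$, gives
$$h^2\|\partial_r(\chi_2\tilde g)\|^2+h^{-2}\|\Phi^{1/2}\chi_2\tilde g\|^2\le C(\|\tilde g\|^2+\|\tilde F\|^2).$$
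So, in the variable $\xi$, bounded sequences of such solutions with $h\to0$ are precompact in $L^2$. Their limits lie in the form domain of $\mathcal A_0$ and solve the limiting equation.

**The eigenvalue persists.** Take a small closed disc about $\mu_0$, in the right half-plane, containing no other eigenvalue of $\mathcal A_0$. Fix $\tilde F=F_0(\xi)\in C_c^\infty$ whose Riesz projection at $\mu_0$ is nonzero. Suppose that $\mathcal A_h$ has no spectrum in the disc along a sequence $h\to0$.

The solutions $\tilde g_h(\mu)$ are uniformly bounded on the boundary circle. Otherwise normalization and compactness would give an eigenvalue of $\mathcal A_0$ on the circle. Hence they converge there to $(\mu-\mathcal A_0)^{-1}F_0$. Their contour integrals vanish, which contradicts the choice of $F_0$. Thus $a\ge c\Gamma^{1/2}$ for large $\Gamma$.

**The uniform bound.** We claim that $(\mu-\mathcal L_p)^{-1}$ is bounded uniformly for $\operatorname{Re}\mu\ge a+1$ and $p\in\mathbb R$. If not, there are unit vectors $f_n$ with $(\mu_n-\mathcal L_{p_n})f_n\to0$. Taking real parts bounds $\langle\mathcal Hf_n,f_n\rangle$, so a subsequence converges to a unit vector $f$.

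If $(\mu_n,p_n)$ is bounded, we get an eigenvalue with real part at least $a+1$. Otherwise, dividing by $|\mu_n|+|p_n|$ gives $(c_1+c_2e^{-y})f=0$ with $(c_1,c_2)\ne0$. Both are impossible.

By the Gearhart–Prüss theorem [19, V.1.11], a Hilbert-space semigroup whose generator has bounded resolvent on $\operatorname{Re}\mu\ge\omega$ is $O(e^{\omega\tau})$. Apply it to $\bigoplus_{p\in\mathbb Q}\mathcal L_p$, and use continuity in $p$. ∎

From now on $\Gamma$ is fixed with $a>3$. How large it must be is specified at the end of §6. Fix $J$ such that $\mathcal L:=\mathcal L_J$ has spectral bound $\sigma>a-1$.

Let $\Pi$ be the finite-rank Riesz projection for the eigenvalues of real part $\sigma$. The semigroup is analytic and compact, so for some $\gamma\in(0,\frac12)$,
$$\|e^{\tau\mathcal L}(1-\Pi)\|\le Ce^{(\sigma-\gamma)\tau}\quad(\tau\ge0),\qquad\|e^{\tau\mathcal L}\Pi\|\le Ce^{\sigma\tau+\gamma|\tau|/2}\quad(\tau\in\mathbb R). \tag{3.3}$$

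## 4. Input and output of the amplifier

Throughout this section $\zeta=1$ in (2.1).

### 4.1. A point source excites the fastest mode

For $\alpha\in\mathbb R$, $\theta\in(0,1]$ and $t\ge\varepsilon$, define the columnar swirl $\Omega^c_\varepsilon x^\perp$ by
$$\Omega^c_\varepsilon=\alpha\varepsilon\,\tilde t^{-2}e^{-y/\tilde t},\qquad\tilde t=t-\varepsilon+\theta\varepsilon\in[\theta t,t].$$

**Lemma 4.** *One can choose $\alpha,\theta$ as follows. Let $B$ solve (2.1) for the sum of (3.1) and $\Omega_1^cx^\perp$, with $B(1)=\delta_0\mathbf e$. Then its profile satisfies*
$$f^c(\tau)=e^{\tau\mathcal L}\varphi+O(e^{(\sigma-\gamma)\tau})\quad(\tau\to\infty),\qquad0\ne\varphi\in\Pi H. \tag{4.1}$$

*Proof.* The added swirl perturbs $\mathcal L$ by an operator of norm $O(e^{-\tau})$. Gronwall's inequality gives $\|f^c\|\le Ce^{(\sigma+\gamma)\tau}$ for $\tau\ge1$. Duhamel's formula and (3.3) then give (4.1) for some $\varphi\in\Pi H$. We must arrange that $\varphi\ne0$.

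Let $\psi\in L^2(e^{-r^2/4\eta})$ be an eigenfunction of the transpose of $\mathcal L$, with eigenvalue $\mu$ of real part $\sigma$. It has mode $-1$. Put $\Psi=t^{-\mu}\psi(x'/\sqrt t)$. Write $\alpha\mathcal M^c$ for the contribution of the added swirl to $\mathcal M$, and $B^\alpha$ for the solution. Then
$$\int\psi\cdot\varphi=\psi(0)\cdot\mathbf e+\alpha\int_1^\infty\!\!\int\Psi\cdot\mathcal M^cB^\alpha. \tag{4.2}$$

The function $\psi$ solves an elliptic system with principal part $\eta\Delta$ and analytic coefficients. So it has a first nonzero Taylor term at $0$, and this term is harmonic. In mode $-1$, the only homogeneous harmonic polynomial fields are the multiples of $\bar{\mathbf e}$ and of $(x_1-ix_2)^2\mathbf e$. In the first case, take $\alpha=0$.

In the second case, normalize $\psi$ so that, with $t'=t-1$,
$$\Psi=(x_1-ix_2)^2\mathbf e+O(r^3+t'r^2)\qquad(r,t'\le1).$$
It suffices to make the double integral in (4.2) nonzero at $\alpha=0$, and then take $\alpha\neq0$ small.

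The part $t'\ge1$ is bounded uniformly in $\theta$, because the inner integral is $O(t^{-2+\gamma})$. For $t'\le1$ we have $|\mathcal M^c|\le Ct'^{-2}$. By (2.2), replacing $B^0$ by $G_{t'}\mathbf e$ and $\Psi$ by its leading term changes the inner integral by $O(t'^{-1/2})$. Since $\mathbf e\cdot\mathbf e=0$, what remains is
$$\frac i2\int_0^1\!\!\int r^3\,\partial_r\big[(t'+\theta)^{-2}e^{-y/(t'+\theta)}\big]G_{t'}\,dx'dt'.$$
The integrand has one sign, and at $\theta=0$ the inner integral equals $-c/t'$ with $c>0$. By Fatou's lemma the expression diverges as $\theta\to0$. So any small $\theta$ works. ∎

### 4.2. The amplified field can be read out

Fix these $\alpha,\theta$. Let $\chi_0$ be a radial bump function in the unit disc with integral one. For $0<\varepsilon\le\ell^2\le1/64$, let $U=U^{\ell,\varepsilon}$, $t\ge\varepsilon$, be the sum of $\Omega^c_\varepsilon x^\perp$ and the heat flow of
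$$\Gamma y^{-1}\chi(r/\ell)x^\perp+4\pi J\big(\delta_0-\ell^{-2}\chi_0(x'/\ell)\big)e_3.$$
This datum has bounded total variation, mean zero, and support in $r\le2\ell$. Hence, uniformly in $\ell$ and $\varepsilon$,
$$|\nabla^kU|\le C_k\min(1,\ell t^{-1/2})\,t^{-1-k/2}e^{-c(r-2\ell)_+^2/t}. \tag{4.3}$$

We attach three fields to $U$.

- Let $B$ solve (2.1) with $B(\varepsilon)=\delta_0\mathbf e$, and put $\mathbf B=e^{-\eta(t-\varepsilon)}(B,\,i\operatorname{div}B)$.
- Let $j(x',t)$ be the bounded solution of $-\partial_tj=\eta\Delta j+\operatorname{curl}(j\times U)$ with $j\to\bar{\mathbf e}$ uniformly as $t\to\infty$. It exists by Duhamel iteration from $t=\infty$, and it is divergence free.
- Let $v_0=e^{-iz}\mathbf v_0(x')$ be smooth, axisymmetric, divergence free and supported in $1\le r\le2$. Let $v=e^{-iz}\mathbf v(x',t)$ solve the Navier–Stokes equations linearized at $U$, with $v(\varepsilon)=e^{\varepsilon\Delta}v_0$.

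**Proposition 5.** *There are $\ell$, $v_0$ and a sequence $\varepsilon\to0$ along which*
$$I:=\int_\varepsilon^\infty\!\!\int_{\mathbb R^2}j\cdot(\mathbf v\times\mathbf B)\,dx'dt\qquad\text{satisfies}\qquad|I|\ge c\,\varepsilon^{2-a}.$$

*Proof.* **Step 1: $v$ and $j$ are nearly free.** The supports of $v_0$ and of the datum of $U$ are separated. So for $v'=v-e^{t\Delta}v_0$, the energy estimate in $L^2(\mathbb R^2)$ and (4.3) give
$$\tfrac d{dt}\|v'\|_2\le(Ct^{-3/2}-1)\|v'\|_2+C\ell e^{-c/t-t}.$$
The factor $e^{-c/t}$ beats the growth factor $e^{C/\sqrt t}$. It also absorbs the powers of $1/t$ lost in parabolic regularity. Thus
$$\|v'(t)\|_{H^k(\mathbb R^2)}\le C_k\ell e^{-c/t-t/2}. \tag{4.4}$$
The maximum principle gives
$$\|j(t)-\bar{\mathbf e}\|_\infty\le\exp\Big(\int_t^\infty\|\nabla U\|_\infty\Big)-1\le C\ell t^{-1}e^{C/\sqrt t}.$$
Put $\Theta=j\times\mathbf v$ and $\Theta_0=\bar{\mathbf e}\times e^{t(\Delta-1)}\mathbf v_0$. Then $I=\iint\mathbf B\cdot\Theta$, and
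$$\|e^{-r^2/8\eta t}\Theta_0\|_2+\ell^{-1}\|e^{-r^2/8\eta t}(\Theta-\Theta_0)\|_2\le Ce^{-c/t-t/2}. \tag{4.5}$$
The constants depend on $v_0$, but not on $\ell$ or $\varepsilon$. The same bounds on $v$ and $j$, with (2.2), show that the times $\varepsilon\le t\le2\varepsilon$ contribute $o(1)$ to $I$ as $\varepsilon\to0$.

**Step 2: the limit $\varepsilon\to0$.** By scaling, the profile of $B$ is $f^L(\tau-2\log\ell)$, where $L=\log(\ell^2/\varepsilon)$. Here $f^L$ is the profile for cutoff radius $1$ and starting time $e^{-L}$.

Let $Z_L=\|e^{L\mathcal L}\varphi\|\ge ce^{(\sigma-\gamma/2)L}$. Along a sequence $L\to\infty$, the vectors $e^{L\mathcal L}\varphi/Z_L$ converge to a unit vector $\varphi_\infty\in\Pi H$. By (3.3) and (4.1),
$$Z_L^{-1}f^c(\tau+L)\to e^{\tau\mathcal L}\varphi_\infty,\qquad\|f^c(\tau+L)\|\le CZ_Le^{(\sigma-\gamma)\tau}\quad(\log2-L\le\tau\le0).$$
By (2.2), the singularity of the norm at $\tau=-L$ is integrable.

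The cutoff changes $t\mathcal M$ by $O(e^\tau)$. For $\tau'\le\tau\le0$, the propagator of the resulting equation is therefore $O(e^{(\sigma+\gamma)(\tau-\tau')})$. Duhamel's formula gives
$$\|f^L(\tau)-f^c(\tau+L)\|\le CZ_Le^{(\sigma+1-\gamma)\tau}\qquad(\tau\le0).$$
For $\tau\ge0$, the mean-zero condition gives $|t\mathcal M|\le Ce^{-\tau/2}$. So $f^L/Z_L$ is bounded on $\tau\ge\log2-L$.

By parabolic smoothing, a subsequence converges, locally in time and together with its gradient, to a bounded solution $f$ on $\mathbb R$. This solution is nonzero. Indeed, $\|e^{\tau\mathcal L}\varphi_\infty\|\ge ce^{(\sigma+\gamma)\tau}$ dominates the error as $\tau\to-\infty$.

**Step 3: the limit $\ell\to0$.** We use the classical Dirichlet-quotient argument [18]. The quotient $\Lambda=\langle\mathcal Hf,f\rangle/\|f\|^2$ satisfies
$$\Lambda'\|f\|^2=-2\|(\mathcal H-\Lambda)f\|^2+2\operatorname{Re}\langle(\mathcal H-\Lambda)f,t\mathcal Mf\rangle\le\tfrac12\|t\mathcal M\|_\infty^2\|f\|^2.$$
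Hence $\Lambda$ has a finite limit as $\tau\to\infty$, the solution $f$ never vanishes, and $\frac d{d\tau}\log\|f\|$ is bounded for $\tau\ge0$.

The normalized translates $f(\tau-2\log\ell)/\|f(-2\log\ell)\|$ are therefore bounded by $Ce^{C|\tau|}$, as are their gradients. Along a sequence $\ell\to0$ they converge to a nonzero solution of $f'=-\mathcal Hf$ with constant Dirichlet quotient. Such a solution is an eigenfunction. In the original variables it is $Q(\nabla)G_t$, with $Q\ne0$ homogeneous. Steps 2 and 3 do not involve $v_0$.

**Step 4: the choice of $v_0$.** Let $\mathbf Q(\nabla)=(Q(\nabla),\,i\nabla\cdot Q(\nabla))$ and $\mathbf K=\mathbf Q(\nabla)(1-\Delta)^{-1}\delta_0$. Take first $L\to\infty$ and then $\ell\to0$. By (4.5) and dominated convergence, $I/(Z_L\|f(-2\log\ell)\|)$ approaches
$$\int_0^\infty\!\!\int e^{-\eta t}\,\mathbf Q(\nabla)G_t\cdot\Theta_0=\frac1{1+\eta}\int\mathbf v_0\cdot(\mathbf K\times\bar{\mathbf e}). \tag{4.6}$$
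The field
$$\omega=\operatorname{curl}(e^{iz}\mathbf K\times\bar{\mathbf e})=e^{iz}(\bar{\mathbf e}\cdot\nabla)\mathbf K$$
is axisymmetric, and analytic off the axis. It cannot vanish identically off the axis. If it did, the nonzero homogeneous polynomial $(\bar{\mathbf e}\cdot\xi)Q(i\xi)$ would be divisible by $1+|\xi|^2$.

Take $v_0=\operatorname{curl}(\chi_3(r)\bar\omega)$, where $\chi_3\ge0$ is a nonzero bump function in $(1,2)$. Then (4.6) equals $(1+\eta)^{-1}\int\chi_3|\omega|^2>0$. Fix a sufficiently small $\ell$ in the sequence. Then $|I|\ge cZ_L\ge c'\varepsilon^{2-a}$ for large $L$ in the sequence. ∎

## 5. An unforced, discretely self-similar flow

Now $\Gamma,J,\alpha,\theta,\ell,v_0$ are fixed, and $\varepsilon\to0$ along the sequence of Proposition 5.

We write $A\lessapprox B$ if $A\le C\varepsilon^{-n}B$, where **$n$ is an absolute constant** and $C$ is independent of $\varepsilon$. In particular, $n$ depends neither on $\Gamma$ nor on the number $n_*$ introduced below.

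### 5.1. Axisymmetric stability

**Lemma 6.** *On axisymmetric fields in $L^2(\mathbb R^3)$, we have $\|T_{\kappa U}(t,t')\|\lessapprox1$ for $\varepsilon\le t'\le t\le2$ and $\kappa\in[0,1]$.*

*Proof.* Write $\kappa U=\Omega x^\perp+We_3$ and $\varpi=2\Omega+r\partial_r\Omega$. For an axisymmetric perturbation $w$, set
$$q=(\partial_zw_r-\partial_rw_z)/r,\qquad g=w_\vartheta/r,\qquad D=y\partial_y^2+2\partial_y.$$
At vertical frequency $\zeta\ne0$, the linearized equations read
$$\begin{aligned}(\partial_t+i\zeta W+\zeta^2-D)q&=\tfrac14W_{yy}\,rw_r+2i\zeta\Omega g,\\(\partial_t+i\zeta W+\zeta^2-D)g&=-\varpi\,w_r/r.\end{aligned}$$
We first treat smooth solutions with $q,g$ rapidly decreasing in $r$, a property that these equations preserve. Define
$$E=\int_0^\infty\Big(\frac{|q|^2}{m_1}+\frac{|g|^2}{m_2}\Big)dy,\qquad m_1=\frac{e^{-y/t}}{t^3}+\frac1{(y+t)^2},\qquad m_2=\frac{e^{-y/t}}{t^2}+\frac1{y+t}.$$
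The cutoff adds to $W$ and $\varpi$ heat flows of smooth, radial, compactly supported functions. With the explicit formulas for the other terms, this gives
$$|W_{yy}-\kappa Jm_1|\le C(y+t)^{-2},\qquad|\Omega|\le C(y+t)^{-1},\qquad|\varpi|\le C\sqrt{m_2}. \tag{5.1}$$

*Velocity bounds.* Norms here are in $L^2(dy)$. Incompressibility gives $w_r/r=-\frac{i\zeta}{2y}\int_0^yw_z$. Hardy's inequality then gives $\|w_r/r\|\le|\zeta|\|w_z\|$. Integration by parts gives
$$\int\bar q\,rw_r\,dy=-i\zeta\big(\|w_r\|^2+\|w_z\|^2\big). \tag{5.2}$$
Together these imply $\|(w_r,w_z)\|\le\|r^2q\|$. Since $y^2m_1+ym_2\le C/t$, we obtain
$$\|w\|\le Ct^{-1/2}E^{1/2},\qquad\|w_r/r\|\le C|\zeta|t^{-1/2}E^{1/2}. \tag{5.3}$$

*Coupling terms.* The integral (5.2) is purely imaginary. So the large term $\kappa Jm_1$ in $W_{yy}$ contributes nothing to $E'$. This is the key cancellation.

By (5.1), the rest of the $W_{yy}$ term and the $\varpi$ term contribute at most $CE^{1/2}\|w_r/r\|$. Since $m_2/m_1\le y+t$, the $\Omega$ term contributes at most $C|\zeta|t^{-1/2}E$.

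*Diffusion terms.* For a positive weight $m$ and $q=mf$,
$$2\operatorname{Re}\int\bar f\,Dq=\int|f|^2Dm-m(0)|f(0)|^2-2\int ym|f_y|^2.$$
Moreover, $t^{-2}e^{-y/t}$ is annihilated by $D-\partial_t$, and $(D-\partial_t)(y+t)^{-k}\le k^2(y+t)^{-k-1}$. Hence $(D-\partial_t)m_i\le4m_i/t$.

Altogether,
$$E'\le\big(4/t+C|\zeta|t^{-1/2}-2\zeta^2\big)E.$$
Since $\sqrt t-\sqrt{t'}\le\sqrt{t-t'}$, the time integral of the last two terms in the bracket is bounded above uniformly in $\zeta$. Therefore
$$E(t)\le C(t/t')^4E(t'). \tag{5.4}$$

*General $L^2$ data.* Evolution for a time $c\varepsilon^2$ is bounded on $L^2$, and maps $L^2$ to $H^3$ with norm $\lessapprox1$. After this time, subtract the free heat flow $w^f$. The remainder has zero datum and force $\mathbb PF$, where $F=-\kappa(U\cdot\nabla w^f+w^f\cdot\nabla U)$.

The projection $\mathbb P$ does not change $q$ or $g$. Also $|F_\vartheta/r|\le|\nabla F|$, and likewise for $\operatorname{curl}F$. So by (4.3),
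$$\int E[\mathbb PF]\,d\zeta\le C\|\langle r\rangle F\|_{H^2}^2\lessapprox\|w^f\|_{H^3}^2.$$
Duhamel's formula, (5.3) and (5.4) finish the proof. ∎

### 5.2. One block

Shift time by setting $u^0(t)=U(t+\varepsilon)$. Then
$$\|u^0(t)\|_\infty\le C\min(\varepsilon^{-1},t^{-3/2}). \tag{5.5}$$
Let $V(t)$ be one of $\pm\operatorname{Re}v(t+\varepsilon)$, $\pm\operatorname{Im}v(t+\varepsilon)$, to be chosen in §6. It solves the equations linearized at $u^0$, with some pressure $\pi$. Also $V=\operatorname{curl}A$ for $A=-\partial_zV\times e_3$. By (4.4), the fields $V,A,\pi$ are $O(e^{-t/2})$ in every $H^k(\mathbb R^2)$.

Set
$$s=\varepsilon^{n_*},\qquad\lambda=s^{-20}.$$
Here $n_*\ge5$ is an absolute constant, chosen large compared with the finitely many exponents hidden in $\lessapprox$ in §§5–6. Define the axisymmetric divergence-free *block*
$$u^\flat=\chi(s^3z)u^0-s^3\chi'(s^3z)\,\nabla\Delta^{-1}u^0_3+s\operatorname{curl}\big(\chi(sz)A\big),$$
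where $\nabla\Delta^{-1}$ acts in $x'$. The field $\nabla\Delta^{-1}U_3$ is the heat flow of an integrable, compactly supported, mean-zero field. So it also obeys (4.3).

The block obeys (5.5), $\|u^\flat\|_2\lessapprox s^{-3/2}$, and $u^\flat(0)$ is a Schwartz function. On $|z|\le1/s$ it equals $u^0+sV$. Its residual $\mathcal E=\partial_tu^\flat-\Delta u^\flat+\mathbb P\operatorname{div}(u^\flat\otimes u^\flat)$ satisfies
$$\|\mathcal E(t)\|_2\lessapprox s^{3/2}(1+t)^{-1}. \tag{5.6}$$

To see this, use the trial pressure $\chi(s^3z)^2P+s\chi(sz)\pi$, where $P$ is the pressure of $u^0$. The terms without $V$ that do not cancel contain a derivative of $\chi(s^3z)$. They have size $s^3$ on a vertical length $s^{-3}$. The remaining terms with $V$ contain a derivative of $\chi(sz)$ or are quadratic. They have size $s^2$ on a vertical length $s^{-1}$. The decay in time follows from (4.3) and (4.4).

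### 5.3. All blocks

Put $u^\flat_k=\lambda^ku^\flat(\lambda^kx,\lambda^{2k}t)$ and $u^\sharp=\sum_{k\in\mathbb Z}u^\flat_k$. We use the scale-invariant quantity
$$[w]_t=t^{-1/4}\|w(t)\|_2+t^{1/2}\|w(t)\|_\infty.$$

**Proposition 7.** *For small $\varepsilon$ there is a Navier–Stokes solution $\bar u=u^\sharp+w$ with all the properties of $\bar u$ and $\bar u_0$ listed in Theorem 2, apart from the existence of $\beta$. It satisfies $\sup_t[w]_t\lessapprox s^{3/2}$.*

*Proof.* **Errors.** By scaling, it suffices to estimate on the period $1/\lambda\le t\le\lambda$. There (5.5) gives
$$\sqrt t\sum_{k\ne0}\|u^\flat_k\|_\infty\lessapprox\lambda^{-1/2},\qquad\sqrt t\sum_k\|u^\flat_k\|_\infty\lessapprox1. \tag{5.7}$$
Let $F=\sum_{i\ne k}u^\flat_i\otimes u^\flat_k$. For $i<k$, bound the $L^2$ norm of a product by $\|u^\flat_i\|_\infty\|u^\flat_k\|_2$. The terms with $k\le0$ sum to $\lessapprox s^{-3/2}\lambda^{-1}$. Those with $k\ge1$ sum to $\lessapprox s^{-3/2}(\lambda t)^{-1/2}$. Hence
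$$t^{1/4}\|F\|_2+t\|F\|_\infty\lessapprox s^{3/2}.$$
By (5.6), the sum $\mathcal E^\sharp$ of the rescaled residuals satisfies $\|\mathcal E^\sharp\|_2\lessapprox s^{3/2}t^{-3/4}$. So $f=-\int_0^te^{(t-t')\Delta}\mathcal E^\sharp dt'$ satisfies $[f]_t\lessapprox s^{3/2}$.

**Linear estimate.** We claim that $\|T_{u^\sharp}(t,t')\|\lessapprox1$ on axisymmetric fields when $t',t$ lie in the period. Outside $[\varepsilon^2,1]$ this is the energy estimate, since $\int\|u^\sharp\|_\infty^2\le C$ there.

On $[\varepsilon^2,1]$, start the integral defining $\mathcal B$ at $t'$, and work with axisymmetric fields in space-time $L^2$. Lemma 6, (S) and Duhamel's formula give $\|(1-\mathcal B_{\kappa u^0})^{-1}\|\lessapprox1$.

Let $\phi_{z_0}(z)=c\sqrt s\,\chi(s(z-z_0))$, normalized by $\int\phi_{z_0}^2dz_0=1$. On the support of $\phi_{z_0}$ we have $|u^\sharp-\kappa u^0|\lessapprox s$, where $\kappa=\chi(s^3z_0)$. The symbol of $e^{t\Delta}\mathbb P\operatorname{div}$ is Lipschitz in the frequency, uniformly in $t$. So Plancherel's theorem gives
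$$\int\|(\phi_{z_0}\mathcal B-\mathcal B\phi_{z_0})F'\|^2dz_0\le C\|\phi_0'\|_2^2\|F'\|^2\le Cs^2\|F'\|^2.$$
Apply the bound for $\kappa u^0$ to $\phi_{z_0}w$, square, and integrate in $z_0$. This yields
$$\|w\|\lessapprox\|(1-\mathcal B_{u^\sharp})w\|+s\|w\|.$$
The last term is absorbed. The energy estimate converts this space-time bound into the claim.

Iterating over periods, and using that $n_*$ is large, we get $\|T_{u^\sharp}(t,t')\|\lessapprox(t/t')^{1/8}$ for all $t'\le t$. By (S),
$$\|T_{u^\sharp}(t,t')\mathbb P\operatorname{div}\|_{2\to2}\lessapprox(t/t')^{1/8}\big(t'^{-1/2}+(t-t')^{-1/2}\big).$$
Thus $\mathcal TF'=-\int_0^tT_{u^\sharp}(t,t')\mathbb P\operatorname{div}F'dt'$ satisfies, for axisymmetric $F'$,
$$\sup_t[\mathcal TF']_t\lessapprox\sup_t\big(t^{1/4}\|F'\|_2+t\|F'\|_\infty\big).$$
The $L^2$ part follows by integration. The $L^\infty$ part follows from it by applying (S) on a short interval ending at $t$.

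**Fixed point.** We must solve
$$w=f+\mathcal T\big(F+u^\sharp\otimes f+f\otimes u^\sharp+w\otimes w\big).$$
This is a contraction on a ball of radius $\lessapprox s^{3/2}$ of axisymmetric, $\lambda$-self-similar fields.

The $L^4$ bound follows by interpolating between $L^2$ and $L^\infty$, separately for $w$ and for each block. The datum is $\bar u_0=\sum_k\lambda^ku^\flat(\lambda^kx,0)$. It has the stated properties because $u^\flat(0)$ is a Schwartz function. ∎

## 6. Proof of Theorem 2

Let $X_\tau$ be the space of divergence-free mode-one fields on $\mathbb R^3$ with finite norm
$$\|b\|_{X_\tau}^2=\tau^{5/2}\int|b|^2e^{|x|^2/4\eta\tau}dx.$$
We use the same norm for general fields. For $\tau\le\tau'$, the embedding $X_\tau\subset X_{\tau'}$ has norm at most $(\tau'/\tau)^{5/4}$. Define the dipole and the dipole moment by
$$D_\tau=\operatorname{curl}(G_\tau\mathbf e),\qquad\mathfrak m(b)=\tfrac12\,\bar{\mathbf e}\cdot\int x\times b.$$
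Then $\mathfrak m(D_\tau)=1$, the norm $\|D_\tau\|_{X_\tau}$ is constant, and $|\mathfrak m(b)|\le C\|b\|_{X_\tau}$.

Expand in the orthogonal functions $\partial^\alpha G_\tau$, whose norms are proportional to $\tau^{(1-|\alpha|)/2}$. For $b\in X_\tau$, the level $|\alpha|=0$ vanishes and the level $|\alpha|=1$ is $\mathfrak m(b)D_\tau$. Hence $e^{\eta t\Delta}:X_\tau\to X_{\tau+t}$ is a contraction, and
$$\|e^{\eta t\Delta}b-\mathfrak m(b)D_{\tau+t}\|_{X_{\tau+t}}\le\Big(\frac\tau{\tau+t}\Big)^{1/2}\|b\|_{X_\tau}, \tag{6.1}$$
$$\|e^{\eta t\Delta}\operatorname{curl}F\|_{X_{\tau+t}}\le C(\tau^{-1/2}+t^{-1/2})\|F\|_{X_\tau}. \tag{6.2}$$

For complex axisymmetric velocities, not necessarily divergence free, define
$$\|u'\|_*=\sum_{k\in\mathbb Z}\ \sup_{2^k\le t\le2^{k+1}}\sqrt t\,\|u'(t)\|_\infty.$$
Suppose $u$ is the sum of a field obeying (5.5) and a field with $\|\cdot\|_*\le\varepsilon$. By (6.2), Duhamel iteration converges on $(0,c\varepsilon^2]$, on $[C,\infty)$, on any interval of length $c\varepsilon^2$, and on intervals of length $c$ in $[1,C]$. Thus, for $\tau\ge t'$,
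$$\|S_u(t,t')\|_{X_\tau\to X_{\tau+t-t'}}\le\begin{cases}C&\text{if }t\le\varepsilon^2\text{ or }t'\ge1,\\ \exp(C\varepsilon^{-2})&\text{in general.}\end{cases} \tag{6.3}$$

**Lemma 8.** *There is an absolute $n_0$ such that, whenever $\|u'\|_*\le\varepsilon^{n_0}$, $t_0\le\varepsilon^2$ and $t_1\ge2\varepsilon^{-2}$,*
$$\|S_{u^0+u'}(t_1,t_0)\|_{X_{2t_0}\to X_{2t_1}}\lessapprox\varepsilon^{-a}.$$

*Proof.* Let the datum have norm one. By (6.3), $\|b(\varepsilon^2)\|_{X_{2\varepsilon^2}}\le C$. On $[\varepsilon^2,1]$ we use the $L^2$ norm with the horizontal weight $e^{r^2/4\eta(t+\varepsilon)}$. We claim that in these norms
$$\|S_{u^0}(t,t')\|\lessapprox\Big(\frac{t+\varepsilon}{t'+\varepsilon}\Big)^{a+1}. \tag{6.4}$$
At frequency $\zeta$, the matrix $\mathcal M$ differs from that of the Batchelor vortex by at most $C(1+|\zeta|+\varepsilon(t+\varepsilon)^{-2})$. The term $C|\zeta|$ is absorbed by the damping $\eta\zeta^2$, and the other terms have bounded integral. So Lemma 3 and Gronwall's inequality give (6.4) for the horizontal components. The vertical component solves an advection–diffusion equation with source $b\cdot\nabla u^0_3$. The advection is skew in the radial weight, so (6.4) holds for it too.

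The horizontally weighted version of (6.2), used on one interval of length $c\varepsilon^2$, shows that $S_{u^0}(t,t')\operatorname{curl}$ obeys (6.4) with an extra factor $(t-t')^{-1/2}$. On $[\varepsilon^2,1]$ we have $|u'|\le\varepsilon^{n_0-1}$. For a large absolute $n_0$, the Duhamel series in $u'$ therefore converges in the norm $\sup_t(t+\varepsilon)^{-a-1}\|b(t)\|$. Hence $\|b(1)\|_2\lessapprox\varepsilon^{-a}$.

By (6.3), also $\|b(1)\|_{X_2}\le\exp(C\varepsilon^{-2})$. Hölder's inequality with weights $1-\varepsilon^2$ and $\varepsilon^2$ gives $\|b(1)\|_{X_{2/\varepsilon^2}}\lessapprox\varepsilon^{-a}$. Finally apply (6.3) on $[1,t_1]$. ∎

**The gain of one block.** Let $b$ solve the induction equation with velocity $u^0+u'$ and datum $\operatorname{curl}(\delta_0\mathbf e)$, with $\|b(t)\|_{X_t}$ bounded. Define
$$\mathcal G(u')=\lim_{t\to\infty}\mathfrak m(b(t))=1+\int_0^\infty\!\!\int\bar{\mathbf e}\cdot\big((u^0+u')\times b\big).$$
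The integral converges because $\|b\|_1\le Ct^{-1/2}\|b\|_{X_t}$.

Both $\mathcal G$ and the propagator of Lemma 8 are holomorphic in $u'$, and are $\lessapprox\varepsilon^{-a}$ on the ball $\|u'\|_*\le\varepsilon^{n_0}$. By Cauchy's estimates, their first two derivatives are $\lessapprox\varepsilon^{-a}$ on the half ball.

We claim that $\mathcal G'(0)\,v(\cdot+\varepsilon)=I$. In the following computation $v$, $j$ and $\mathbf B$ are evaluated at time $t+\varepsilon$. The first variation of $b$ is $\operatorname{curl}A_1$, where
$$\partial_tA_1=\eta\Delta A_1+u^0\times\operatorname{curl}A_1+v\times b,\qquad A_1(0)=0.$$
Its dipole moment is $\bar{\mathbf e}\cdot\int A_1$. The equation for $j$ gives $\frac d{dt}\int j\cdot A_1=\int j\cdot(v\times b)$. Integration in $z$ picks out $\hat b$ at $\zeta=1$. Its horizontal datum is $ie_3\times\mathbf e\,\delta_0=\mathbf e\,\delta_0$, so it equals $\mathbf B$. This proves the claim.

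By Proposition 5, we can choose $V$ among its four candidates so that
$$|\mathcal G(0)+s\mathcal G'(0)V|\ge\tfrac12s|I|\ge cs\,\varepsilon^{2-a}. \tag{6.5}$$

**The period map.** Let $t_0=s^3$, $t_1=s^{-3/2}$ and $u^m=\mathbf 1_{[t_0,t_1]}(u^0+sV)$. By (5.5), $\|u^m-u^0-sV\|_*\lessapprox s^{3/2}$. So $\mathfrak g=\mathcal G(u^m-u^0)$ differs from $\mathcal G(0)+s\mathcal G'(0)V$ by $\lessapprox s^{3/2}\varepsilon^{-a}$. Since $n_*$ is large, (6.5) gives
$$|\mathfrak g|\ge c's\,\varepsilon^{2-a}.$$

Outside $[t_0,t_1]$ the propagator $S_{u^m}$ is the heat flow. In particular $\mathfrak g=\mathfrak m(S_{u^m}(t_1,t_0)D_{t_0})$. Apply (6.1) on $[1/\lambda,t_0]$, Lemma 8 on $[t_0,t_1]$, and (6.1) on $[t_1,\lambda]$. Since $(\lambda t_0)^{-1/2}+(t_1/\lambda)^{1/2}\le s^{3/2}$, we get
$$\|S_{u^m}(\lambda,1/\lambda)b-\mathfrak g\,\mathfrak m(b)D_{\lambda+t_1}\|_{X_{2\lambda}}\lessapprox s^{3/2}\varepsilon^{-a}\|b\|_{X_{2/\lambda}}. \tag{6.6}$$

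We now replace $u^m$ by $\bar u$. On $[1/\lambda,\lambda]$ write
$$\bar u=u^m+u'+u'',\qquad u''=\mathbf 1_{[t_0,t_1]}(u^\flat-u^0-sV),$$
and extend $u'$ by zero to other times. By Proposition 7, (5.5) and (5.7), $\|u'\|_*\lessapprox s^{3/2}\log\lambda\lessapprox s^{3/2}$. By the derivative bound, adding $u'$ changes the propagator by $\lessapprox s^{3/2}\varepsilon^{-a}$.

The field $u''$ obeys (5.5) and is supported in $|z|\ge1/s$. At times $t\in[t_0,t_1]$, (6.3) controls $b(t)$ in $X_{t+1/\lambda}$. Measure the source $u''\times b$ in the wider norm $X_{t+4t_1}$. On its support this gains a factor $Cs^{-6}\exp(-cs^{-2}/t_1)$. By Duhamel's formula and (6.3), adding $u''$ changes the propagator by at most $\exp(C\varepsilon^{-2}-c's^{-1/2})$. This is negligible because $n_*\ge5$. So (6.6) holds for $\bar u$.

Let $\mathcal R_\lambda b=\lambda b(\lambda\,\cdot)$. It maps $X_\tau$ to $X_{\tau/\lambda^2}$ with norm $\lambda^{-3}$, and $\mathcal R_\lambda D_\tau=\lambda^{-3}D_{\tau/\lambda^2}$. The period map $M=\mathcal R_\lambda S_{\bar u}(\lambda,1/\lambda)$ on $X_{2/\lambda}$ therefore satisfies
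$$\|\lambda^3\mathfrak g^{-1}M-P_0\|\lessapprox s^{1/2},\qquad P_0b=\mathfrak m(b)D_{(\lambda+t_1)/\lambda^2}.$$
Here $P_0$ is a rank-one projection of bounded norm, and the error tends to zero as $\varepsilon\to0$. By stability of Riesz projections, $M$ has an eigenvalue $\mu$ with
$$|\mu|\ge\tfrac12\lambda^{-3}|\mathfrak g|\ge c\,\varepsilon^{61n_*+2-a}.$$

The number $n_*$ is absolute. So by Lemma 3 we may choose $\Gamma$ at the outset such that $a>(61+40N)n_*+3$. Then $|\mu|>\lambda^{2N}$ for small $\varepsilon$.

Evolve an eigenvector over one period and extend it by scaling. This gives $\beta$, which is bounded at positive times by (S). ∎

## 7. Proof of Theorem 1

Apply Theorem 2 with $N+2$ in place of $N$. Replace $\beta$ by a nonzero real or imaginary part. Then $\beta=\mathcal C_{\bar u}\beta$ and $[\beta]_t\le Ct^{N+2}$ for $t\le1$. By uniqueness at positive times, $\beta$ does not vanish identically on any interval $(0,T]$.

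For $T=\lambda^{-2n}$ with $n\in\mathbb N$, and for $\gamma>0$, let $Y_\gamma$ be the space of real fields on $\mathbb R^3\times(0,T]$ with norm $\sup_t(t/T)^{-\gamma}[w]_t$. The kernel bound in §2 gives
$$\|\mathcal B(f\otimes w)\|_{Y_\gamma}+\|\mathcal C(f\times w)\|_{Y_\gamma}\le C_\gamma\sup_t\big(\sqrt t\|f\|_\infty\big)\|w\|_{Y_\gamma}. \tag{7.1}$$

**Lemma 9.** *For all $\gamma>0$ outside a finite set, $1-\mathcal B_{\bar u}$ and $1-\mathcal C_{\bar u}$ have right inverses on $Y_\gamma$, with norms independent of $T$.*

*Proof.* The two cases are identical, so we treat the first. By scaling take $T=1$. Let $M_1=\mathcal R_\lambda T_{\bar u}(\lambda^2,1)$, acting on all divergence-free $L^2$ fields.

Since $\bar u(t)\in L^4$, the map $w\mapsto\bar u(t)\otimes e^{(t-1)\Delta}w$ is compact on $L^2$ for $t>1$. By Duhamel's formula, $M_1$ is a compact perturbation of a rescaled heat operator of norm $\lambda^{-1/2}$. So its spectrum outside the unit disc consists of finitely many eigenvalues.

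Choose $\gamma$ so that the circle of radius $\lambda^{2\gamma}$ avoids them. Let $P_+$ and $P_-$ be the spectral projections for the outside and the inside of this circle.

To solve $(1-\mathcal B_{\bar u})w=f$, write $w=f+w'$. Then $w'$ must solve the linearized equation with force $-\mathbb P\operatorname{div}(\bar u\otimes f+f\otimes\bar u)$. The values $w_k=\mathcal R_{\lambda^k}w'(\lambda^{2k})$, $k\le0$, must satisfy $w_{k+1}=M_1w_k+h_k$, where $\|h_k\|_2\le C\lambda^{2\gamma k}\|f\|_{Y_\gamma}$. Take
$$w_k=\sum_{i<k}M_1^{k-1-i}P_-h_i-\sum_{k\le i<0}M_1^{k-1-i}P_+h_i.$$
Then $\|w_k\|_2\le C\lambda^{2\gamma k}\|f\|_{Y_\gamma}$. By (S), the resulting $w'$ lies in $Y_\gamma$. It tends to zero in $L^2$ as $t\to0$, so it satisfies the integral equation. ∎

**The initial data.** The field $A_0(x)=\int_0^1\bar u_0(\theta x)\times\theta x\,d\theta$ is a bounded vector potential for $\bar u_0$, smooth away from $0$. Let $\mathscr U$ consist of the fields
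$$u_{\rm in}=u_*+\operatorname{curl}\big(\chi(|x|/\delta)A_0\big),\qquad u_*\in C_c^\infty(\mathbb D),\quad\operatorname{div}u_*=0,\quad0<\delta<\tfrac18.$$
The second term is $O(\delta^{1/2})$ in $L^2$, so $\mathscr U$ is dense.

Identify fields on $\mathbb T^3$ with fields on $[-\frac12,\frac12)^3$, extended by zero. Let $e^{t\Delta_{\mathbb D}}$, $\mathcal B^{\mathbb D}$ and $\mathcal C^{\mathbb D}$ be the operators of $\mathbb D$, made to act on fields on $\mathbb R^3$ by restriction and extension. The last two satisfy (7.1). The fields
$$d=e^{t\Delta_{\mathbb D}}u_{\rm in}-e^{t\Delta}\bar u_0,\qquad d_b=e^{\eta t\Delta_{\mathbb D}}b_{\rm in}$$
are bounded in $L^4\cap L^\infty$ for $t\le1$, because the singularities at the origin cancel.

**Comparison with the torus.** On $\mathbb R^3$ there is nothing to compare. On the torus the kernel is the periodization of the whole-space kernel. So for $p=2,\infty$ and $t\le1$,
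$$\|(\mathcal B^{\mathbb D}-\mathcal B)F(t)\|_p\le C\int_0^t\Big(\|F\|_2+(t-t')^{-1/2}\|F\|_{L^p(|x|>1/4)}\Big)dt', \tag{7.2}$$
and likewise for $\mathcal C$. We claim that
$$\|\bar u(t)\|_{L^4(|x|>1/4)}\le C,\qquad\|\bar u(t)\|_{L^\infty(|x|>1/4)}\le Ct^{-2/5}. \tag{7.3}$$
Since $|e^{t\Delta}\bar u_0|\le C/|x|$, it suffices to treat $\bar u_1=\mathcal B(\bar u\otimes\bar u)$. This field is $\lambda$-self-similar and continuous in $L^2$, with $[\bar u_1]_t\le C$ and $|\nabla\bar u_1|\le C/t$. Hence for each $\delta'>0$ we have $\sqrt t\,|\bar u_1|\le\delta'$ when $|x|\ge C_{\delta'}\sqrt t$.

Let $\varrho(x)=\min(|x|,1)$. The inequality $\varrho(x)\le\varrho(\tilde x)+\varrho(x-\tilde x)$ and the kernel bound give
$$\|\varrho\bar u_1(t)\|_2\le C_{\delta'}\sqrt t+C\delta'\int_0^t(t-t')^{-1/2}t'^{-1/2}\|\varrho\bar u_1(t')\|_2\,dt'.$$
For small $\delta'$ this yields $\|\varrho\bar u_1\|_2\le C\sqrt t$. Interpolating with the bounds on $\bar u_1$ and $\nabla\bar u_1$ proves (7.3).

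**The fixed point.** Seek $u=\bar u+d+w$ and $b=d_b+c$. The mild form of (1.1) on $\mathbb D$ is
$$\begin{aligned}(1-\mathcal B_{\bar u})w&=\mathcal N_1:=\mathcal B^{\mathbb D}(u\otimes u-b\otimes b)-\mathcal B(\bar u\otimes\bar u)-\mathcal B_{\bar u}w,\\(1-\mathcal C_{\bar u})c&=\mathcal N_2:=\mathcal C^{\mathbb D}(u\times b)-\mathcal C_{\bar u}c.\end{aligned}$$
Choose exponents allowed by Lemma 9 as follows. Take $\gamma_1\in(0,\frac18)$. If $b_{\rm in}\ne0$, take $\gamma_2=\gamma_1$. If $b_{\rm in}=0$, take $\gamma_2\in(N+1,N+2)$; in this case $\mathcal N_2$ is linear and homogeneous in $c$.

We have $\|\bar u\otimes d\|_2+\|\bar u\otimes d_b\|_2\le Ct^{-1/8}$. Together with (7.1)–(7.3), this shows that in $Y_{\gamma_1}\times Y_{\gamma_2}$:

- $(\mathcal N_1,\mathcal N_2)(0,0)=O(T^{1/8})$;
- $(\mathcal N_1,\mathcal N_2)$ has Lipschitz constant $O(T^{1/10}+R)$ on the ball of radius $R$.

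Let $\mathcal K_1,\mathcal K_2$ be the right inverses from Lemma 9. Fix $R$ small, then $T$ small, and multiply $\beta$ by a small constant. For each $\rho\in[-1,1]$, the contraction principle gives a unique solution in the ball of
$$w=\mathcal K_1\mathcal N_1(w,c),\qquad c=\rho\beta+\mathcal K_2\mathcal N_2(w,c). \tag{7.4}$$
Since $(1-\mathcal C_{\bar u})\beta=0$, this is a mild solution $(u^\rho,b^\rho)$ of (1.1).

**Conclusion.** The solution differs from the heat flow of its datum by $O(t^{1/4})$ in $L^2$, so it lies in $C([0,T];L^2)$. It is bounded by $Ct^{-1/2}$, hence smooth for $t>0$, and it satisfies the energy equality between positive times. Letting the earlier time tend to zero gives $L^2_tH^1_x$ regularity and equality in (1.2). Continue it after $T$ by any Leray–Hopf solution. This proves (1).

Suppose two of these solutions have the same $c$. The first equation in (7.4) is a contraction in $w$, so they have the same $w$. The second equation then shows that they have the same $\rho$. This proves (2).

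Finally, let $b_{\rm in}=0$. For $\rho=0$, the second equation in (7.4) gives $b^0\equiv0$. For $\rho\ne0$, part (2) gives $b^\rho\not\equiv0$, and $b^\rho\in Y_{\gamma_2}$ gives the bound $Ct^N$.

On each interval $[t',T]$ with $t'>0$, we have $\|\operatorname{curl}(u^\rho\times b^\rho)\|_2\le C\|b^\rho\|_{H^1}$. The Dirichlet-quotient computation of §4.2, with $-\eta\Delta$ in place of $\mathcal H$, then gives $\Lambda'\le C(1+\Lambda)$. So a nonzero field cannot vanish at a later time. By the energy estimate, a field that vanishes at a positive time stays zero. Hence $b^\rho(t)\ne0$ for every $t\in(0,T]$. This proves (3). ∎

## References

1. C. Miao, W. Ye, *On the weak solutions for the MHD systems with controllable total energy and cross helicity*, arXiv:2208.08311.
2. Y. Li, Z. Zeng, D. Zhang, *Non-uniqueness of weak solutions to 3D magnetohydrodynamic equations*, J. Math. Pures Appl. 165 (2022).
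3. M. Dai, *Instantaneous blowup and non-uniqueness of smooth solutions of MHD*, arXiv:2604.08684.
4. C. Miao, Y. Nie, W. Ye, *Sharp non-uniqueness of weak solutions to 2D magnetohydrodynamic equations*, arXiv:2605.25097.
5. M. Giardi, L. Székelyhidi Jr., *Onsager's conjecture for ideal magnetohydrodynamics*, arXiv:2609.19506.
6. H. Jia, V. Šverák, *Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?*, J. Funct. Anal. 268 (2015).
7. D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).
8. T. Y. Hou, Y. Wang, C. Yang, *Nonuniqueness of Leray–Hopf solutions to the unforced incompressible 3D Navier–Stokes equation*, arXiv:2509.25116.
9. T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.
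10. M. Cadiot, A. Ionescu, H. Jia, S. Palasek, *On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier–Stokes equations, II*, arXiv:2611.27984.
11. Yu. B. Ponomarenko, *Theory of the hydromagnetic generator*, J. Appl. Mech. Tech. Phys. 14 (1973).
12. A. D. Gilbert, *Fast dynamo action in the Ponomarenko dynamo*, Geophys. Astrophys. Fluid Dyn. 44 (1988).
13. V. Navarro-Fernández, D. Villringer, *Spectral instability in the smooth Ponomarenko dynamo*, Ann. PDE 12 (2026).
14. M. Coti Zelati, M. Sorella, D. Villringer, *Smooth autonomous fast dynamo action on the three-torus*, arXiv:2609.04153.
15. G. K. Batchelor, *Axial flow in trailing line vortices*, J. Fluid Mech. 20 (1964).
16. G. K. Batchelor, A. E. Gill, *Analysis of the stability of axisymmetric jets*, J. Fluid Mech. 14 (1962).
17. Th. Gallay, C. E. Wayne, *Invariant manifolds and the long-time asymptotics of the Navier–Stokes and vorticity equations on $\mathbb R^2$*, Arch. Ration. Mech. Anal. 163 (2002).
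18. C. Bardos, L. Tartar, *Sur l'unicité rétrograde des équations paraboliques et quelques questions voisines*, Arch. Ration. Mech. Anal. 50 (1973).
19. K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.
20. M. Sermange, R. Temam, *Some mathematical questions related to the MHD equations*, Comm. Pure Appl. Math. 36 (1983).
21. M. P. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, Invent. Math. (2025).
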